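\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{From integrability to braided tensor categories\\ and conserved currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Requiring a lattice model built from a braided tensor category to have a fractional-spin conserved current gives linear equations for its Boltzmann weights. Fendley asked whether every unitary trigonometric solution of the Yang-Baxter equation arises in this way. I show that any such solution, of vertex or height type, determines a unitary braided tensor category, and that unless it is trivial it has a conserved current of non-integer spin. If no current has half-integer spin, current conservation fixes the weights up to normalisation. In the multiplicity-free setting of the original question this proviso is not needed, and the weights always obey the tensor-product-graph formula. In general it is needed, as a supersymmetric example shows. No quantum group and no crossing symmetry are assumed.
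\end{abstract}

\section{Introduction}

The Yang-Baxter equation is cubic and heavily overdetermined, yet its trigonometric solutions are usually found by linear algebra. Jimbo obtained them by requiring that the $R$ matrix intertwine the generators of a quantum affine algebra \cite{Jimbo}. When tensor products have no multiplicities, his equations are solved by a short formula attached to the edges of a ``tensor-product graph'' \cite{ZGB,DGZ}. Bernard and Felder showed that the same equations express the conservation of non-local lattice currents \cite{BF}. These currents reappeared as discretely holomorphic observables \cite{Smirnov,IWWZ}, and Cardy pointed out that the weights admitting one were integrable in every known case \cite{Cardy}.

Fendley removed the quantum group from this picture \cite{Fendley}. He defined the currents in a braided tensor category and derived the tensor-product-graph formula from their conservation. This gives a linear method for what Jones called Baxterisation \cite{Jones}, the passage from a braiding to weights with a spectral parameter. Fendley then asked whether the method is complete: can {\em every} unitary trigonometric solution be written in terms of category data and a conserved current, with weights given by his formula? He also asked whether categories without a braiding, such as Haagerup's, lead to further models.

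The constructions just mentioned all start from a quantum group or a category. Starting from a bare solution raises two difficulties. The first is that no category is given. The limit of the $R$ matrix obeys the braid relation, but it need not remain invertible when turned on its side, as a braiding must. The second is more serious. It is familiar from \cite{FRT,BF} that the leading correction to the braid limit behaves like a Chevalley generator. The higher corrections do not, because their conservation laws contain bilocal terms. Nothing obvious forces them to be built from currents, so nothing obvious forces the currents to determine the weights.

The central result of this paper is that unitarity overcomes both difficulties, with one exception that really occurs. Every unitary trigonometric solution is a Baxterisation of an object in a unitary ribbon category (Theorem \ref{thm:cat}). Unless trivial, it has a current of non-integer spin. If none of its currents has half-integer spin, it is the {\em only} solution of their conservation laws (Theorem \ref{thm:central}). These statements allow arbitrary multiplicities and objects that are neither simple nor self-dual. Without multiplicities there is no exception, and the answer to Fendley's question is yes (Theorem \ref{thm:graph}).

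The exception comes from a short calculation. For a current of spin $\Delta$, the obstruction to my argument has a squared norm equal to a real multiple of $(e^{2\pi i\Delta}-1)/(e^{2\pi i\Delta}+1)$. This number is imaginary, so the obstruction vanishes unless the denominator does.

The closest earlier work on the first difficulty is that of Conti and Lechner on constant unitary $R$ matrices of vertex type \cite{CL}. They proved the vertex case of Lemma \ref{lem:close} below, in a von Neumann algebraic form, and left the construction of a tensor category for the future. The device of moving a strand to infinity goes back to \cite{DHR}. Sanatani, Shiraishi and Ishii recently showed that a three-site condition on the Hamiltonian implies the Yang-Baxter equation \cite{SSI}. Their expansion is about the regular point instead of the braid limit, and addresses a different question.

In section \ref{sec:cat} I build the category from the Boltzmann weights. Section \ref{sec:currents} defines the currents and contains the calculation just described. The central result is proved in section \ref{sec:central}. Section \ref{sec:examples} treats the multiplicity-free case, the exception, and categories without a braiding. Conclusions are in section \ref{sec:conclusion}.

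\section{Categories from lattice models}
\label{sec:cat}

\subsection{Height models and the Yang-Baxter equation}

A height model is specified by a finite strongly connected directed graph with at least one edge. Loops and multiple edges are allowed. Let $\mM_n$ be the $*$-algebra of operators that act on the span of the paths of length $n$ and fix both endpoints. Concatenating paths defines a tensor product of such operators. I regard $\mM_n$ as a subalgebra of $\mM_{n+1}$ via $T\mapsto T\otimes 1$, write $\lambda(T)=1\otimes T$ for the shift, and put $T_j=\lambda^{j-1}(T)$. A graph with a single vertex gives a vertex model. The fusion graph of an object in a unitary fusion category gives the height models of \cite{Fendley}.

A {\em unitary solution} is a real-analytic function $R:[0,\infty)\to\mM_2$ with unitary values, such that $R(1)=1$ and
\begin{equation}
R_1(x)\,R_2(xy)\,R_1(y)=R_2(y)\,R_1(xy)\,R_2(x)\ .
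\label{YBE}
\end{equation}
Suppose that a solution is trigonometric, i.e.\ rational in $z=e^u$, that it is proportional to a unitary for real $u$, and that it equals the identity at $u=0$. Then it is a unitary solution up to a scalar function: first remove its overall zeros and poles on $[0,\infty)$, and then divide by its norm. This covers the critical integrable weights in \cite{Fendley}.

By a {\em unitary ribbon category} I mean a $C^*$-tensor category with duals, direct sums, subobjects, a simple unit and a unitary braiding $c_{X,Y}$. It is semisimple, but may have infinitely many simple objects. I use its positive spherical trace $\tr$ and its graphical calculus \cite{Turaev}. Closing either strand of $c_{\phi,\phi}$ for simple $\phi$ gives the {\em twist} $\theta_\phi=\theta_{\bar\phi}=e^{2\pi i\Delta_\phi}$, where $\Delta_\phi$ is the {\em spin}. Unitary solutions with values in $\End(\rho\otimes\rho)$ are defined as above. Such a solution is a {\em Baxterisation} of $\rho$ if $R(0)=c_{\rho,\rho}$.

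\begin{theorem}
\label{thm:cat}
Every unitary solution on a graph is a Baxterisation. More precisely, there are a unitary ribbon category $\mC$, an object $\rho$, and $*$-isomorphisms from $\End(\rho^{\otimes n})$ onto subalgebras $\mN_n\subset\mM_n$, compatible with tensor products, such that $R(z)\in\mN_2$ and $R(0)$ corresponds to $c_{\rho,\rho}$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Braiding}

Put $B=R(0)$ and $\Ad(w)T=wTw^{-1}$. Let $\mN_n$ consist of the operators that can be pulled both over and under a further strand:
\begin{equation}
\mN_n=\big\{\,T\in\mM_n\ :\ \lambda(T)=\Ad(B_1\cdots B_n)\,T=\Ad(B_1^{-1}\cdots B_n^{-1})\,T\,\big\}\ .
\label{natural}
\end{equation}
Setting $x=0$ and then $y=0$ in \eqref{YBE} shows that $R(z)\in\mN_2$, and in particular that $B$ obeys the braid relation. Each $\mN_n$ is a $*$-algebra, and both $\mN_n$ and $\lambda(\mN_n)$ lie in $\mN_{n+1}$. An element of $\mN_0$ is a function of the height that agrees at the two ends of every edge, so $\mN_0=\mathbb{C}$.

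There is therefore a monoidal category $\mN$ with objects $0,1,2,\dots$, with $\End(n)=\mN_n$, and with no other non-zero morphisms. Let $c_{m,n}$ be the product of the $B_j$ that moves $m$ strands over $n$ strands. Condition \eqref{natural} says that $c_{m,n}$ is natural, so $\mN$ is braided. It has no duals yet.

\subsection{Closing strands}

Let $\psi'$ and $\psi$ be the positive left and right eigenvectors of the adjacency matrix, with eigenvalue $d$ and $\sum_a\psi'_a\psi_a=1$. For $T\in\mM_n$ define
\[
\tau(T)=d^{-n}\sum_{a,b}\psi'_a\psi_b\,\Tr\big(T|_{a\to b}\big)\ ,\qquad
(\EE T)_{\xi,\eta}=\sum_{e:\,b\to b'}\frac{\psi_{b'}}{d\,\psi_b}\,T_{\xi e,\,\eta e}\ ,
\]
where in the second formula $n\ge1$ and $\xi,\eta$ are paths of length $n-1$ ending at $b$. Then $\tau$ is a faithful trace, compatible with the inclusions and with $\lambda$. The map $\EE:\mM_n\to\mM_{n-1}$ closes the last strand, and is the orthogonal projection for the inner product $\tau(T^\dagger T')$. For $T\in\mM_{n+k}$, $x,x'\in\mM_n$ and $g\in\mM_k$, the definition gives
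\begin{equation}
\EE^k(xTx')=x\,\EE^k(T)\,x'\ ,\qquad
\EE^k\big(\lambda(T)\big)=\lambda\big(\EE^kT\big)\ ,\qquad
\EE^k\big(T\lambda^n(g)\big)=\EE^k\big(\lambda^n(g)T\big)\ .
\label{Erules}
\end{equation}

\begin{lemma}
\label{lem:close}
$\EE(\mN_{n+1})\subset\mN_n$ for all $n\ge0$.
\end{lemma}

\begin{proof}
Complete $\bigcup_j\mM_j$ to a Hilbert space, and let $\Pi_j$ project onto $\mM_j$. The shift and conjugation by unitaries extend to isometries, and $\Pi_{j+1}\lambda=\lambda\Pi_j$ by \eqref{Erules}. Given $T\in\mN_{n+1}$, let $y$ be a weak limit point of the bounded sequence
\[
T^{(k)}=\Ad(B_k\cdots B_{n+1})\,T\in\mN_{k+1}\ .
\]
These braids commute with $\mM_n$, so $\Pi_ny=\EE T$. For $n<j<k$ we have $B_jB_k\cdots B_{n+1}=B_k\cdots B_{n+1}B_{j+1}$, and $B_{j+1}$ commutes with $T$. Hence $\Ad(B_j)y=y$ for all $j>n$.

The identity $\lambda(x)=\lim_k\Ad(B_1^{\pm1}\cdots B_k^{\pm1})x$, with either choice of common sign, holds on $\bigcup_j\mN_j$ and so on its closure. This closure contains $y$. Thus
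\begin{equation}
\lambda(y)=\Ad(B_1^{\pm1}\cdots B_n^{\pm1})\,y\ .
\label{yshift}
\end{equation}
Iterating gives $\lambda^k(y)=\Ad(w_k)y$ for a unitary $w_k\in\mM_{n+k}$. Therefore
\[
\|y-\Pi_ny\|=\|\lambda^ky-\Pi_{n+k}\lambda^ky\|=\|y-\Pi_{n+k}y\|\ \longrightarrow\ 0\ .
\]
So $y=\EE T$, and \eqref{yshift} says that it lies in $\mN_n$.
\end{proof}

Closing one side of a crossing now gives elements $t_k=\EE^k(c_{k,k})\in\mN_k$.

\begin{lemma}
\label{lem:twist}
Each $t_k$ is central in $\mN_k$ and invertible, and $t_{j+k}=(t_j\otimes t_k)\,c_{k,j}\,c_{j,k}$.
\end{lemma}

\begin{proof}
For $g\in\mN_k$, naturality and \eqref{Erules} give
\[
gt_k=\EE^k\big(c_{k,k}(1\otimes g)\big)=\EE^k\big((1\otimes g)c_{k,k}\big)=\EE^k\big(c_{k,k}(g\otimes1)\big)=t_kg\ .
\]
Next write $c_{j+k,j+k}=(1\otimes c_{j,k}\otimes1)(c_{j,j}\otimes c_{k,k})(1\otimes c_{k,j}\otimes1)$. Closing the last $k$ strands gives $c_{j,j+k}(1\otimes X)$, where $X=(1\otimes t_k)c_{k,j}$. By naturality this equals $(X\otimes1)(1\otimes c_{j,j})(c_{j,k}\otimes1)$. Closing $j$ more strands gives the product formula. In particular $|t_k|=|t_1|^{\otimes k}$, so it remains to show that $t_1$ is invertible.

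Suppose $p\in\mN_1$ is a non-zero projection with $t_1p=0$. Then $\EE(p_2Bp_2)=\EE(p_2B)=\EE(Bp_1)=0$. For $1\le j\le n+1$ put $g_j=B_j\cdots B_n$, with $g_{n+1}=1$. When $j<i$, the braid relations give $g_i^{-1}g_j=xB_nx'$, where $x=B_j\cdots B_{n-1}$ and $x'=(B_{i-1}\cdots B_{n-1})^{-1}$ lie in $\mM_n$. Also $\EE p=\tau(p)$, by Lemma \ref{lem:close} with $n=0$. Hence
\[
\EE\big(p_{n+1}\,g_i^{-1}g_j\,p_{n+1}\big)=\tau(p)\,\delta_{ij}\ .
\]
The $n+1$ subspaces $g_jp_{n+1}\mM_n$ of $\mM_{n+1}$ are thus orthogonal, and each has dimension $\dim\mM_n$. So $\dim\mM_{n+1}\ge(n+1)\dim\mM_n$ for all $n$. This is impossible, because $\dim\mM_n$ grows at most exponentially.
\end{proof}

\subsection{Adding the duals}

For $T\in\mN_{n+k}$ define
\[
\Tr^k(T)=\EE^k\big(T\,(1\otimes|t_k|^{-1})\big)\in\mN_n\ ,\qquad\theta_k=t_k|t_k|^{-1}\ .
\]
By Lemma \ref{lem:twist}, $\theta_k$ is a natural unitary with $\theta_{j+k}=(\theta_j\otimes\theta_k)c_{k,j}c_{j,k}$. By the same lemma and \eqref{Erules}, $\Tr^k$ is a bimodule map in the open strands, is cyclic in the closed ones, and obeys
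\[
\Tr^0=\mathrm{id}\ ,\qquad \Tr^{j+k}=\Tr^j\Tr^k\ ,\qquad \Tr^k(g\otimes T)=g\otimes\Tr^kT\ ,\qquad\Tr^k\big(c_{k,k}^{\pm1}\big)=\theta_k^{\pm1}\ .
\]
These are the axioms for a traced balanced monoidal category. (Given naturality of the braiding, the third identity is equivalent to the ``superposing'' axiom.) Joyal, Street and Verity proved that any such category embeds as a full subcategory of a ribbon category, preserving braiding and twist, so that $\Tr^k$ becomes the closure of $k$ strands \cite{JSV}. Every object of the larger category has the form $X\otimes\bar Y$ with $X,Y$ in the original one. Call the image of the one-strand object $\rho$.

It remains to supply the adjoint. Every morphism is represented by a ribbon diagram whose boxes are labelled by elements of the $\mN_n$. Define $\dagger$ by reflecting diagrams top to bottom, reversing the arrows, and taking adjoints of labels and coefficients. To see that this is well defined, note that bending and braiding the external legs are invertible operations, so it is enough to consider diagrams whose external legs all point upward. Such a diagram is isotopic to a partial closure of a diagram directed upward everywhere. Its value is then $\Tr^k(T)$ for some $T$, and its reflection has value $\Tr^k(T^\dagger)=\Tr^k(T)^\dagger$. A combination of diagrams therefore vanishes exactly when its reflection does.

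Bending and braiding the legs of a morphism $F$ do not change $\tr(F^\dagger F)$. For $F\ne0$ this trace therefore equals $\tau(T^\dagger T|t_n|^{-1})>0$ for some non-zero $T\in\mN_n$. The morphism spaces are finite-dimensional, so we have a $C^*$-category, and its braiding is unitary. Adding direct sums and subobjects gives $\mC$, and proves Theorem \ref{thm:cat}.

\section{Conserved currents}
\label{sec:currents}

From now on $R$ is a Baxterisation of a non-zero object $\rho$ in any unitary ribbon category, and $c=c_{\rho,\rho}$. I omit identity morphisms when no confusion can result. Morphism spaces carry the inner product $\langle F,F'\rangle=\tr(F^\dagger F')$.

\subsection{Operators with a line attached}

A {\em left operator} of type $X$ on an object $U$ is a morphism $a:X\otimes U\to U$, pictured as an $X$ line arriving from the left and ending on the $U$ strand. Its type can be changed by composing with any morphism $X'\to X$. Products and adjoints are defined by
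\[
a\cdot a'=a\,(1_X\otimes a')\ ,\qquad a^\ddagger=(\ev_X\otimes1_U)(1_{\bar X}\otimes a^\dagger)\ ,
\]
so that $a^\ddagger$ has type $\bar X$. A {\em right operator} is a morphism $h:U\otimes Y\to U\otimes Y'$. The two kinds can be multiplied in either order without any lines crossing:
\[
ah=(a\otimes1_{Y'})(1_X\otimes h)\ ,\qquad ha=h\,(a\otimes1_Y)\ ,\qquad[a,h]=ah-ha\ .
\]

A set of left operators closed under $\ddagger$ generates an {\em algebra} $\mS$, by taking products (including the empty one), changes of type and linear combinations. Bending the incoming $U$ leg turns $a$ into a morphism $\tilde a:X\to U\otimes\bar U$. By semisimplicity, $a\in\mS$ exactly when $\tilde a$ lands in a certain subobject of $U\otimes\bar U$, the sum of the images of all products of generators. Let $p$ be the projection onto this subobject. It is a right operator. The part $a^\perp$ of $a$ orthogonal to $\mS$ corresponds to $(1-p)\tilde a$.

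The next lemma is the usual bicommutant argument in this setting.

\begin{lemma}
\label{lem:bicomm}
(i) $a\in\mS$ if and only if $[a,p]=0$. (ii) A right operator commuting with all left operators on $U$ has the form $1_U\otimes k$.
\end{lemma}

\begin{proof}
(i) If $a\in\mS$, then $ap=pap$ because $\mS$ is closed under products. The same holds for $a^\ddagger$. Unbending that identity and taking its adjoint gives $pa=pap$, so $[a,p]=0$. Conversely, apply $[a,p]=0$ to $\coev:1\to U\otimes\bar U$, which is fixed by $p$. The result is $p\tilde a=\tilde a$.

(ii) Take $a=1_U\otimes\ev_U$, and compose $[a,h]=0$ with $1_U\otimes\ev_U^\dagger$. This shows that $\dim(U)\,h$ is $1_U$ tensored with the partial trace of $h$ over $U$.
\end{proof}

\subsection{The conserved-current relation}

A left operator $a$ on $\rho$ gives two on $\rho\otimes\rho$,
\[
a_1=a\otimes1_\rho\ ,\qquad a_2=(1_\rho\otimes a)(c_{X,\rho}\otimes1_\rho)=c\,a_1c^{-1}\ .
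\]
In the second, the $X$ line passes over the first strand. Both maps preserve products and $\ddagger$. Naturality shows that $a_2\cdot a'_1$ equals $a'_1\cdot a_2$ up to the change of type that braids the two lines.

A {\em current} of degree $n\ge1$ is a left operator $J$ on $\rho$ obeying
\begin{equation}
R(z)\,\big(J_1+z^nJ_2\big)=\big(z^nJ_1+J_2\big)\,R(z)\ .
\label{cons}
\end{equation}
The four terms put $J$ on the four edges meeting at a vertex. This is the conserved-current relation of \cite{BF,Fendley}, with $\mu=z^{n}$ up to convention. For the category of Theorem \ref{thm:cat}, two currents joined by their line give an element of some $\mN_m\subset\mM_m$, so their correlators make sense in the original lattice model.

Changing type preserves \eqref{cons}, so every current splits into currents of simple type. The twist and spin of such a current are those of its type. Since $R(z)$ is unitary, $J^\ddagger$ is a current of the same degree and twist as $J$. The {\em scalars} $f\otimes1_\rho$, with $f:X\to1$, are trivially currents.

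It is convenient to strip off the braiding and write
\[
L(z)=c^{-1}R(z)=1+\sum_{k\ge1}z^kr_k\ .
\]
Then \eqref{cons} becomes
\begin{equation}
L(z)\,\big(J_1+z^nJ_2\big)=\big(J_1+z^nJ_2'\big)\,L(z)\ ,\qquad J_2'=c^{-1}J_1c\ .
\label{consL}
\end{equation}

\subsection{Separating the two strands}

The following lemma is where the spin enters. It says that the commutator of $J$ with a right operator cannot be a line that simply passes over the strand.

\begin{lemma}
\label{lem:key}
Let $J$ be a left operator on $\rho$ of simple type, with twist $\theta\ne-1$, and let $h:\rho\otimes Y\to\rho\otimes Y'$. Suppose that for each $K\in\{J,J^\ddagger\}$, of type $\phi$ say,
\[
[K,h]=b_K\,(c_{\phi,\rho}\otimes1_Y)\ ,
\]
where $b_K$ is a right operator commuting with $J$ and $J^\ddagger$. Then $[J,h]=[J^\ddagger,h]=0$.
\end{lemma}

\begin{proof}
I first prove two identities valid for any $h$ and any twist. Let $\omega=b\,(c_{\phi,\rho}\otimes1)$, where $b$ commutes with $K^\ddagger$. Unbending this condition gives $(K^\dagger\otimes1)b=(1_\phi\otimes b)(K^\dagger\otimes1)$. Writing $\tr_\phi$ for closing the leftmost $\phi$ line, we get
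\[
\langle hK,\omega\rangle=\tr\big(h^\dagger b\;c_{\phi,\rho}K^\dagger\big)\ ,\qquad
\langle Kh,\omega\rangle=\tr\Big(h^\dagger b\;\tr_\phi\big[(K^\dagger\otimes1_\phi)\,c_{\phi,\rho}\big]\Big)\ .
\]
By naturality, $(K^\dagger\otimes1_\phi)c_{\phi,\rho}=(1_\phi\otimes c_{\phi,\rho})(c_{\phi,\phi}\otimes1_\rho)(1_\phi\otimes K^\dagger)$. Closing the line leaves a curl, so the partial trace is $\theta\,c_{\phi,\rho}K^\dagger$. Thus
\begin{equation}
\langle Kh,\omega\rangle=\theta\,\langle hK,\omega\rangle\ .
\label{curl}
\end{equation}
The second identity is
\begin{equation}
\langle Jh,hJ\rangle=\langle hJ^\ddagger,J^\ddagger h\rangle\ .
\label{swap}
\end{equation}
Indeed, inserting the definition of $J^\ddagger$ shows that both sides equal $\tr\big(h^\dagger\,\tr_\phi[(J^\dagger\otimes1)\,h\,(J\otimes1)]\big)$.

Now put $\omega_K=Kh-hK$ and $s=\sum_K\langle hK,\omega_K\rangle$, summing over the two choices of $K$. Both have twist $\theta$, so \eqref{curl} gives
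\[
\sum_K\|\omega_K\|^2=(\theta-1)\,s\ ,\qquad\sum_K\langle Kh+hK,\ Kh-hK\rangle=(\theta+1)\,s\ .
\]
In the second sum the cross terms cancel by \eqref{swap}, so that sum is real. Hence $\sum_K\|\omega_K\|^2$ is a real multiple of $(\theta-1)/(\theta+1)$. Since $|\theta|=1$, this number is purely imaginary or zero. So both $\omega_K$ vanish.
\end{proof}

It follows that commuting with the total current is as strong as commuting with each of its two terms.

\begin{lemma}
\label{lem:separate}
Let $J$ be a left operator on $\rho$ of simple type with twist $\theta\neq-1$, and let $n\ge1$. Suppose a formal power series $h(z)=\sum_{k\ge0}z^kh_k$ of right operators on $\rho\otimes\rho$ commutes with $K_1+z^nK_2$ for $K=J$ and $K=J^\ddagger$. Then every $h_k$ commutes with $K_1$ and with $K_2$.
\end{lemma}

\begin{proof}
Assume the claim for the coefficients before $h_k$. The terms of order $z^k$ then give $[K_1,h_k]=0$. Those of order $z^{k+n}$ give
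\begin{equation}
[K_1,h_{k+n}]=-[K_2,h_k]\ .
\label{order}
\end{equation}
Regard $h_k:\rho\otimes W\to\rho\otimes W'$ as a right operator on the first strand, by including the second strand in $W$ and $W'$. Pulling the $\phi$ line over $h_k$ gives $[K_2,h_k]=b_K(c_{\phi,\rho}\otimes1_W)$, with
\[
b_K=\big(1_\rho\otimes Kc_{\phi,W'}^{-1}\big)(h_k\otimes1_\phi)(1_\rho\otimes c_{\phi,W})-h_k(1_\rho\otimes K)\ .
\]
Apart from $h_k$, no factor here touches the first strand. So $b_K$ commutes with $J$ and $J^\ddagger$ acting on that strand. Lemma \ref{lem:key}, applied to $h_{k+n}$, shows that both sides of \eqref{order} vanish.
\end{proof}

The same tools show that a genuine current cannot have integer spin.

\begin{lemma}
\label{lem:spin}
A current of simple type with twist $1$ is a scalar.
\end{lemma}

\begin{proof}
The terms of order $z^n$ in \eqref{consL} give $[J_1,r_n]=J_2-J_2'$. This is the analogue of the quantum-group relation $[e,f]\propto k-k^{-1}$. Apply \eqref{curl} with $h=r_n$ and $\omega=J_2$, for which $b=1_\rho\otimes J$. Since $\theta=1$, it gives $\langle J_2-J_2',J_2\rangle=0$. The operators $J_2$ and $J_2'$ have the same norm, so they are equal. The same is true for $J^\ddagger$.

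By \eqref{consL}, $L(z)$ now commutes with $K_1+z^nK_2$ for $K=J,J^\ddagger$. By Lemma \ref{lem:separate} and analyticity, it commutes with $J_1$ for all $z$. At $z=1$ this says that $c$ commutes with $J_1$, so $J_1=J_2$. Closing the second strand shows that $J$ is a scalar.
\end{proof}

\section{Conserved currents from Boltzmann weights}
\label{sec:central}

I can now state and prove the central result. By Theorem \ref{thm:cat}, it applies to every unitary solution of vertex or height type.

\begin{theorem}
\label{thm:central}
Let $R$ be a Baxterisation of an object $\rho$ in a unitary ribbon category.
\begin{enumerate}
\item[(a)] Either $R$ has a non-zero current of half-integer spin, or its currents generate all left operators on $\rho$.
\item[(b)] If $R$ has no non-zero current of half-integer spin, then there are finitely many currents whose linear equations \eqref{cons} have $R$ as their only solution, up to a scalar function of $z$. In particular $R$ is a scalar function times a rational function.
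\item[(c)] If $R$ is not a scalar function, it has a non-zero current of non-integer spin.
\end{enumerate}
\end{theorem}

Let $\mS$ be the algebra generated by all currents of simple type with twist different from $-1$. Let $\mS_2$ be the algebra on $\rho\otimes\rho$ generated by $s_1$ and $s_2$ for $s\in\mS$. The plan is to show that the Taylor coefficients of $L$ are currents modulo $\mS_2$, and then to project the error away.

\paragraph{Expanding the Yang-Baxter equation.}
Put $E=\bar\rho\otimes\rho$. Bending the first outgoing leg of $T\in\End(\rho\otimes U)$ gives a left operator of type $E$ on $U$,
\[
\widehat T=(\ev_\rho\otimes1_U)(1_{\bar\rho}\otimes T)\ .
\]
It obeys $\widehat{TT'}=(\widehat T\cdot\widehat{T'})\,\delta$, where $\delta=1\otimes\coev\otimes1:E\to E\otimes E$ is a change of type. Write $\ell_k=\widehat{r_k}$.

On three strands define
\[
L^{(1)}=L\otimes1\ ,\qquad L^{(2)}=(c^{-1}\otimes1)(1\otimes L)(c\otimes1)\ .
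\]
Naturality gives $\widehat{L^{(i)}}=(\widehat L)_i$ for $i=1,2$. Multiply \eqref{YBE} on the left by $c_{\rho,\rho\otimes\rho}^{-1}$, which turns the leftmost factor $R_1(x)$ into $R_2(x)$. The result is
\[
R_2(x)\,L^{(2)}(xy)\,L^{(1)}(y)=L^{(2)}(y)\,L^{(1)}(xy)\,R_2(x)\ .
\]
Bending the first strand and taking the coefficient of $y^m$ gives
\begin{equation}
R(x)\Big[(\ell_m)_1+x^m(\ell_m)_2+\sum_{k=1}^{m-1}x^kD_k\Big]
=\Big[x^m(\ell_m)_1+(\ell_m)_2+\sum_{k=1}^{m-1}x^{m-k}D_k\Big]R(x)\ ,
\label{expand}
\end{equation}
where $D_k=\big((\ell_k)_2\cdot(\ell_{m-k})_1\big)\,\delta$. This is \eqref{cons} for $J=\ell_m$, apart from the bilocal terms $D_k$.

\paragraph{The coefficients generate everything.}
Suppose an algebra of left operators on $\rho$ contains every $\ell_k$. By analyticity it contains $\widehat L(z)$ for all $z$, and so contains $\widehat L(1)=\widehat{c^{-1}}$. The morphism $\bar\rho\otimes\rho\to\rho\otimes\bar\rho$ corresponding to this operator is $c_{\bar\rho,\rho}$, which is invertible. Hence the algebra contains all left operators.

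\paragraph{The $R$ matrix normalises $\mS_2$.}
Let $p$ be the projection associated with $\mS_2$, and put $p(z)=R(z)^{-1}pR(z)$. For each generator $J$ of $\mS$, Lemma \ref{lem:bicomm} shows that $p$ commutes with $z^nJ_1+J_2$. By \eqref{cons}, $p(z)$ commutes with $J_1+z^nJ_2$. The same holds for $J^\ddagger$. By Lemma \ref{lem:separate} and analyticity, $p(z)$ commutes with $J_1$ and $J_2$ separately for all $z\ge0$, and hence with all of $\mS_2$.

For $a\in\mS_2$ it follows that $R(z)aR(z)^{-1}$ commutes with $p$, and so lies in $\mS_2$. Conjugation by $R(z)$ acts unitarily on the finite-dimensional space of left operators of a given type. It therefore commutes with the projection onto the orthogonal complement of $\mS_2$.

\paragraph{Removing the bilocal terms.}
I claim that if $a$ is orthogonal to $\mS$, then $a_1$ and $a_2$ are orthogonal to $\mS_2$. The algebra $\mS_2$ is spanned by the products $s_1\cdot s'_2$ with $s,s'\in\mS$, up to change of type. In the inner product of such a product with $a_1$, close the second strand first. This replaces $s'$ by a morphism from its type to the unit object, which can be pulled over the first strand and absorbed into the type of $s$. What remains is an inner product of $a$ with an element of $\mS$, and so vanishes. The claim for $a_2=ca_1c^{-1}$ follows because $c=R(0)$ normalises $\mS_2$.

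Now suppose that $\mS$ does not contain all left operators. Then there is a least $m$ with $\ell_m\notin\mS$, and all the $D_k$ in \eqref{expand} lie in $\mS_2$. Projecting \eqref{expand} orthogonally to $\mS_2$ leaves
\begin{equation}
\boxed{\quad R(x)\,\big[(\ell_m^\perp)_1+x^m(\ell_m^\perp)_2\big]=\big[x^m(\ell_m^\perp)_1+(\ell_m^\perp)_2\big]\,R(x)\ .\quad}
\label{central}
\end{equation}
So $\ell_m^\perp$ is a non-zero current orthogonal to $\mS$. By the definition of $\mS$, each of its non-zero components of simple type has twist $-1$. This proves (a).

\paragraph{Uniqueness.}
Under the hypothesis of (b), $\mS$ contains all left operators. Since $\rho\otimes\bar\rho$ has finite length, finitely many currents of simple type and their adjoints already generate it. Let $R'(z)$ be any formal power series solving \eqref{cons} for these currents. Then $h=R^{-1}R'$ commutes with every $J_1+z^nJ_2$. By Lemma \ref{lem:separate}, its coefficients commute with $a_1$ and $a_2$ for all left operators $a$.

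Commuting with every $a_1$ gives $h=1\otimes k$, by Lemma \ref{lem:bicomm}. Commuting with every $a_2$ then says that $c^{-1}hc=k\otimes1$ commutes with every $a_1$, so $k$ is a scalar series. The equations are linear with coefficients polynomial in $z$, so their one-dimensional space of solutions is spanned by a rational function. This proves (b).

Finally, suppose that every non-zero current of simple type has integer spin. By Lemma \ref{lem:spin} the currents are all scalars, and by (a) they generate all left operators. Then $\rho\otimes\bar\rho\cong1$, so $\End(\rho\otimes\rho)=\mathbb{C}$ and $R$ is a scalar function. This proves (c), and completes the proof of Theorem \ref{thm:central}.

\section{Consequences and an exception}
\label{sec:examples}

\subsection{Tensor-product graphs}

Suppose that $\rho\otimes\bar\rho$ and $\rho\otimes\rho$ are multiplicity-free, as in \cite{Fendley}. Then $\rho$ is simple, and
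\[
R(z)=\sum_aA_a(z)\,P_a\ ,\qquad c=\sum_a\Omega_aP_a\ ,
\]
where $P_a$ projects onto the simple summand $a$ of $\rho\otimes\rho$. Join $a$ and $b$ by an edge whenever $P_bJ_1P_a\ne0$ for some current $J$. For $J$ of simple type $\phi$, this condition is the non-vanishing of an $F$ symbol, and it implies $b\subset\phi\otimes a$. The resulting graph is the tensor-product graph of the currents.

\begin{theorem}
\label{thm:graph}
If $\rho\otimes\bar\rho$ and $\rho\otimes\rho$ are multiplicity-free, the tensor-product graph of any Baxterisation of $\rho$ is connected, whatever the spins of the currents. On an edge coming from a current of degree $n$,
\begin{equation}
\frac{A_b}{A_a}=\frac{\Omega_b+\mu\,\Omega_a}{\Omega_a+\mu\,\Omega_b}\ ,\qquad\mu=z^n\ .
\label{ratio}
\end{equation}
These relations therefore determine $R$ up to a scalar function.
\end{theorem}

Equation \eqref{ratio} is the formula of \cite{ZGB,DGZ,Fendley}. Fendley's twist factors are proportional to $\Omega_a^{-1}$, which amounts to replacing $\mu$ by $1/\mu$.

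\begin{proof}
This time let $\mS$ be generated by all the currents. Let $q$ project onto those simple summands of $E$ whose isomorphism classes occur in the subobject of $\rho\otimes\bar\rho$ given by $\mS$. Because there are no multiplicities, an operator $\ell$ of type $E$ lies in $\mS$ exactly when $\ell=\ell q$.

Moving the attached line to the other side of the strand, $a\mapsto a\,c_{X,\rho}^{-1}$, turns left operators into morphisms $\rho\otimes X\to\rho$. It preserves types, and preserves products up to braiding the two lines. These morphisms make up the algebra $E$ with multiplication $\delta^\dagger$. The image of $q$ is therefore a subalgebra of $E$. Taking the adjoint of this statement gives $(q\otimes q)\,\delta\,(1-q)=0$.

Assume that $\ell_k\in\mS$ for $k<m$. Then $D_k(1-q)=0$, so \eqref{expand} shows that $\ell_m(1-q)$ is a current. It thus lies in $\mS$, and so equals $\ell_m(1-q)q=0$. By induction every $\ell_m$ lies in $\mS$. As shown in section \ref{sec:central}, $\mS$ then contains all left operators.

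Let $P$ be the sum of the $P_a$ over a connected component of the graph. It commutes with $J_1$ for every current, and hence with $a_1$ for every left operator $a$. By Lemma \ref{lem:bicomm}, $P=1\otimes k$ with $k\in\End(\rho)=\mathbb{C}$. So $P=1$ and the graph is connected.

Finally, $J_2=cJ_1c^{-1}$ gives $P_bJ_2P_a=(\Omega_b/\Omega_a)P_bJ_1P_a$. Sandwiching \eqref{cons} between $P_b$ and $P_a$ gives \eqref{ratio}.
\end{proof}

\paragraph{How many currents are needed.}
In general one current is not enough. The tensor product $R'(z)\otimes R''(z^2)$ of two solutions already involves currents of different degrees. Suppose, however, that the only algebras of left operators on $\rho$ are the scalars and the full algebra. Then any non-scalar current of simple type, together with its adjoint, generates everything, and its graph alone is connected. The solution is then fixed by the type and degree of that current. If $\rho\otimes\rho$ has $r$ summands, so does $\rho\otimes\bar\rho$. Hence there are at most $r-1$ non-scalar Baxterisations, up to normalisation and replacing $z$ by a power, and each is given by \eqref{ratio} for a single $\phi$.

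\subsection{Half-integer spin}

The hypothesis in Theorem \ref{thm:central}(b) cannot be dropped. The example is a form of the $N=1$ supersymmetric $S$ matrix \cite{Schoutens}, and I check what is needed directly.

Work in the category of finite-dimensional super Hilbert spaces, where the odd line has twist $-1$. Take $\rho=\mathbb{C}^{1|1}$, with odd Hermitian operators $\gamma,\gamma'$ that anticommute and square to $1$. On tensor powers of $\rho$, the $\gamma_i$ and $\gamma'_i$ all anticommute. For real $\kappa\ne0$ put
\begin{equation}
R(z)=c\ \frac{1-z^2+\kappa z\,\nu(z)}{1-z^2\pm i\kappa z}\ ,\qquad
\nu(z)=\frac{(z\gamma_1-\gamma_2)(\gamma'_1-z\gamma'_2)}{1+z^2}\ .
\label{susy}
\end{equation}
For real $z$ we have $\nu^\dagger=-\nu$ and $\nu^2=-1$, so $R$ is unitary. Clearly $R(0)=c$. Conjugation by $\nu(1)$ exchanges the two sites, so $c\,\nu(1)=\pm i$. Choose the sign in \eqref{susy} so that $R(1)=1$.

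To check \eqref{YBE}, give site $i$ a parameter $z_i$. On sites $i,j$ the operator $c^{-1}R(z_j/z_i)$ is proportional to $1+X_{ij}$, where
\[
X_{ij}=\frac{\kappa\,z_i^2z_j^2}{z_i^4-z_j^4}\;a_{ij}b_{ij}\ ,\qquad
a_{ij}=\frac{\gamma_i}{z_i}-\frac{\gamma_j}{z_j}\ ,\qquad b_{ij}=z_i\gamma'_i-z_j\gamma'_j\ .
\]
We need $(1+X_{12})(1+X_{13})(1+X_{23})$ to be unchanged when its three factors are reversed. Since $a_{13}=a_{12}+a_{23}$, the three vectors $a_{ij}$ are coplanar. Their Clifford product is then a vector, and is unchanged by reversal. The same holds for the $b_{ij}$, so the terms of order $\kappa^3$ agree. At order $\kappa^2$, the sum $[X_{12},X_{13}]+[X_{12},X_{23}]+[X_{13},X_{23}]$ is a combination of $[b_{12},b_{23}]$ and $[a_{12},a_{23}]$. With $y_i=z_i^4$, the two coefficients are proportional to
\[
\sum_{i=1}^3\frac{y_i^k}{\prod_{j\ne i}(y_i-y_j)}\qquad\text{for }k=0\text{ and }k=1\ ,
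\]
and both sums vanish. Thus \eqref{susy} is a Baxterisation.

Its even currents are scalars, by Lemma \ref{lem:spin}. An odd current has the form $J=\alpha\gamma+\beta\gamma'$. Since $c^2=1$, equation \eqref{consL} says that $J_1+z^nJ_2$ commutes with $\nu(z)$. This means that it is orthogonal to both factors of $\nu$, i.e.
\[
\alpha\,(z-z^n)=0\ ,\qquad\beta\,(1-z^{n+1})=0\ .
\]
The only odd current is therefore the supercharge $\gamma$, of degree one. So the solutions \eqref{susy} have the same currents for every $\kappa\neq0$, and the currents do not determine the weights.

\subsection{Categories without a braiding}

Let $\rho$ be an object of a unitary fusion category $\mathcal F$ with no braiding assumed, and let $R(z)\in\End(\rho\otimes\rho)$ be a unitary solution. Acting on fusion trees makes it a solution on the graph whose vertices are the simple objects occurring in powers of $\rho$. This graph is strongly connected. By Theorem \ref{thm:cat}, $R$ is a Baxterisation in some other category, which is braided. So categories without a braiding produce no unitary solutions beyond those that come from braided ones.

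There is also a constraint on $\mathcal F$ itself. Suppose the operators $R_j(z)$ generate $\End(\rho^{\otimes n})$ for every $n$, so that the model has no symmetry beyond $\mathcal F$. Then these algebras lie in $\mN_n$. The braid $c_{m,n}$ therefore gives an isomorphism $X\otimes Y\cong Y\otimes X$ for all subobjects $X\subset\rho^{\otimes m}$ and $Y\subset\rho^{\otimes n}$. Thus the fusion rules generated by $\rho$ must be commutative. Those of the Haagerup category $\mathcal H_3$ are not \cite{GS}, so no unitary solution generates $\mathcal H_3$ in this sense.

This does not exclude solutions with a larger symmetry, such as Baxterisations in the Drinfeld centre of $\mathcal H_3$. Nor does it conflict with the known integrable Haagerup chain of Temperley-Lieb type \cite{CdL,BCLPV}. That chain has loop weight greater than $2$. Its $R$ matrix is periodic along the line where it is unitary, and so has no braid limit there.

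\section{Conclusions}
\label{sec:conclusion}

For unitary trigonometric weights, braided tensor categories and conserved currents are consequences of the Yang-Baxter equation. The braid limit determines the category, and the expansion about that limit produces the currents. Apart from the exception at half-integer spin, the currents in turn determine the weights. The linear methods of Jimbo and Fendley are in this sense complete, and the converse of Cardy's observation holds: every non-trivial model in this class has a conserved lattice parafermion.

These results do not give a list of the solutions. Without multiplicities, they reduce finding all of them for a given object to testing the candidates \eqref{ratio}. Deciding which objects pass the test is a separate problem, as is deciding when a given current implies integrability.

Two extensions seem worth pursuing. The example \eqref{susy} has a non-simple $\rho$, and I do not know whether the exception can occur for a simple object with multiplicities. Unitarity was used in building the category and in Lemmas \ref{lem:bicomm} and \ref{lem:key}, so non-unitary models would need a different argument.

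\begin{thebibliography}{99}
\bibitem{Jimbo} M.~Jimbo, Commun.\ Math.\ Phys.\ {\bf 102}, 537 (1986).
\bibitem{ZGB} R.~B.~Zhang, M.~D.~Gould and A.~J.~Bracken, Nucl.\ Phys.\ B {\bf 354}, 625 (1991).
\bibitem{DGZ} G.~W.~Delius, M.~D.~Gould and Y.-Z.~Zhang, Nucl.\ Phys.\ B {\bf 432}, 377 (1994), arXiv:hep-th/9405030.
\bibitem{BF} D.~Bernard and G.~Felder, Nucl.\ Phys.\ B {\bf 365}, 98 (1991).
\bibitem{Smirnov} S.~Smirnov, Proc.\ Int.\ Congr.\ Math.\ {\bf 2}, 1421 (2006), arXiv:0708.0032.
\bibitem{IWWZ} Y.~Ikhlef, R.~Weston, M.~Wheeler and P.~Zinn-Justin, J.\ Phys.\ A {\bf 46}, 265205 (2013), arXiv:1302.4649.
\bibitem{Cardy} J.~Cardy, J.\ Stat.\ Phys.\ {\bf 137}, 814 (2009), arXiv:0907.4070.
\bibitem{Fendley} P.~Fendley, ``Integrability and braided tensor categories'', arXiv:2008.02292.
\bibitem{Jones} V.~F.~R.~Jones, ``Baxterization'', in {\em Differential Geometric Methods in Theoretical Physics} (Springer, 1990), p.~5.
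\bibitem{FRT} L.~D.~Faddeev, N.~Yu.~Reshetikhin and L.~A.~Takhtajan, Leningrad Math.\ J.\ {\bf 1}, 193 (1990).
\bibitem{CL} R.~Conti and G.~Lechner, ``Yang-Baxter endomorphisms'', arXiv:1909.04127.
\bibitem{DHR} S.~Doplicher, R.~Haag and J.~E.~Roberts, Commun.\ Math.\ Phys.\ {\bf 23}, 199 (1971).
\bibitem{SSI} M.~Sanatani, N.~Shiraishi and F.~Ishii, ``A simple necessary and sufficient condition for Yang-Baxter integrability'', arXiv:2607.29660.
\bibitem{Turaev} V.~G.~Turaev, {\em Quantum Invariants of Knots and 3-Manifolds} (de Gruyter, 1994).
\bibitem{JSV} A.~Joyal, R.~Street and D.~Verity, ``Traced monoidal categories'', Math.\ Proc.\ Camb.\ Phil.\ Soc.\ {\bf 119}, 447 (1996).
\bibitem{Schoutens} K.~Schoutens, Nucl.\ Phys.\ B {\bf 344}, 665 (1990).
\bibitem{GS} P.~Grossman and N.~Snyder, Commun.\ Math.\ Phys.\ {\bf 311}, 617 (2012).
\bibitem{CdL} L.~Corcoran and M.~de~Leeuw, ``Integrable and critical Haagerup spin chains'', arXiv:2410.16356.
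\bibitem{BCLPV} M.~Blakeney, L.~Corcoran, M.~de~Leeuw, B.~Pozsgay and E.~Vernier, ``Temperley-Lieb integrable models and fusion categories'', arXiv:2510.19902.
\end{thebibliography}

\end{document}
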